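\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}{Conjecture}
\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Fix}{Fix}

\title{The groups interpretable in a torsion-free hyperbolic group}
\author{Claude}
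\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cM$ be elementarily equivalent to a non-cyclic torsion-free hyperbolic group. We show that every group interpretable in $\cM$ has a definable subgroup of finite index which is definably isomorphic to a product of copies of $\cM$ and of centralizers. In particular $\cM$ interprets no infinite field. Along the way we show that the theory of $\cM$ does not have the finite cover property. The proofs rely on Sela's results on imaginaries and Diophantine envelopes.
\end{abstract}

\section{Introduction}

Throughout, $\G$ is a non-cyclic torsion-free hyperbolic group. Sela proved that $Th(\G)$ is stable \cite{Sel13}, and one of the first things to ask of a stable theory is which groups and fields it interprets. Perin, Pillay, Sklinos and Tent \cite{PPST} proposed the following answers.

\begin{conjecture}\label{Field}
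No model of $Th(\G)$ interprets an infinite field.
\end{conjecture}

\begin{conjecture}\label{Group}
A group interpretable in a model $\cM$ of $Th(\G)$ embeds definably in a Cartesian power of $\cM$.
\end{conjecture}

Their main theorem is that the generic type of $\G$ is foreign to every interpretable abelian group. For free groups more is now known. Dente-Byron and Sklinos \cite{BS} ruled out infinite definable fields. Sklinos \cite{Skl24} ruled out infinite interpretable fields, and showed that interpretable abelian groups are internal to centralizers. For general $\G$, Guirardel and Perin \cite{GP} classified the irreducible varieties with a group law given by words: they are the products of copies of $\G$ and of centralizers. They ask for a classification of the definable and interpretable groups \cite[Problem 1.9]{GP}. As far as we know, Conjecture \ref{Field} was open for general $\G$, and the classification was open even for free groups.

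We classify the interpretable groups up to finite index. Here and below, definitions may use parameters, and $C(a)$ is the centralizer of $a$.

\begin{thmIntro}\label{Main}
Let $H$ be a group interpretable in a model $\cM$ of $Th(\G)$. Then $H$ has a definable subgroup of finite index which is definably isomorphic to
$$\cM^k\times C(a_1)\times\dots\times C(a_l)$$
for some $k,l\geq 0$ and nontrivial $a_1,\dots,a_l\in\cM$.
\end{thmIntro}

Thus Conjecture \ref{Group} holds up to finite index. This qualification is necessary, since $H\times\Z/2\Z$ is interpretable whenever $H$ is, while $\cM$ is torsion-free. Conjecture \ref{Field} follows in full.

\begin{corIntro}\label{Skew}
Let $\cM$ be a model of $Th(\G)$. No infinite field or skew field is interpretable in $\cM$. Every infinite definably simple group interpretable in $\cM$ is definably isomorphic to $\cM$.
\end{corIntro}

To handle arbitrary models we need the following result, due to Sklinos \cite{Skl18,Skl24} when $\G$ is free.

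\begin{thmIntro}\label{NFCP}
$Th(\G)$ does not have the finite cover property.
\end{thmIntro}

As in \cite{PPST}, we take Sela's analysis of definable sets as given. Besides stability, we use his description of imaginaries and his theorem on envelopes, stated as Facts \ref{Elim} and \ref{Env}. Both come from the preprint \cite{SelIX}. The envelope theorem is written out there for free groups. Its extension to torsion-free hyperbolic groups is also Sela's; it rests on \cite{Sel09} and is explained in the proof of \cite[Theorem 8]{Sel12}. We do not reprove these results.

The plan is as follows. Section \ref{Model} recalls them, proves Theorem \ref{NFCP}, and constructs two independent models $M_1,M_2$ whose elements have very different lengths. In Section \ref{Closed} we prove that the group $N=\gen{M_1,M_2}$ is algebraically closed, and that it contains representatives for the imaginaries we need. The argument descends through a hierarchy of real trees, in the spirit of \cite{Sel05}. Section \ref{Normal} gives normal forms in $N$. In Section \ref{Groups} we apply these to a product $bg$ of generic elements $b\in M_2$, $g\in M_1$ of $H$, and read off homomorphisms from $H$ to the home sort. Amalgams of independent copies of a tower are used in \cite{BS,Skl24}, and the action of a group on its own functions is the starting point of \cite{GP}.

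\section{Some model theory of $\G$}\label{Model}

By a \emph{centralizer} we mean the centralizer of a nontrivial element. In every model, roots are unique, centralizers are abelian and malnormal, and $C(a)/C(a)^m$ is cyclic of order $m$. We name the elements of $\G$ by constants. For stability theory we refer to \cite{Pil96}.

\subsection{Imaginaries}

\begin{definition}
A \emph{block} is one of the following, where $m,n$ are fixed integers, possibly zero:
\begin{itemize}
\item an element, or a centralizer;
\item a set $C(a)^m\,x\,C(b)^n$, together with $C(a)$ and $C(b)$;
\item a set $\{t^mxt^n: t\in C(a)\}$, together with $C(a)$.
\end{itemize}
A \emph{basic imaginary} is a finite tuple of blocks, taken either as it stands or up to simultaneous conjugation.
\end{definition}

This covers the corrected list of basic sorts recorded in \cite[Section 3.1]{Skl24}, which is longer than the list in \cite{PPST}. We omit the degenerate blocks with $a=1$ or $b=1$, which carry no information.

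\begin{fact}[{\cite[Theorems 4.4 and 4.5]{SelIX}}]\label{Elim}
For every definable equivalence relation there is a definable way of assigning to each class a finite set, of bounded size, of tuples of basic imaginaries, so that distinct classes receive distinct sets.
\end{fact}

Let $A\supseteq\G$ be a set of real parameters. The following imaginaries will be called \emph{elementary over $A$}:
\begin{itemize}
\item[(E1)] the conjugacy class of a centralizer;
\item[(E2)] the conjugacy class of an element;
\item[(E3)] a double coset $ZxZ'$, where each of $Z,Z'$ is trivial or is $C(a)$ with $a\in\gen A$;
\item[(E4)] a coset of $C(a)^m$ in $C(a)$, where $a\in\gen A$ and $m\geq1$.
\end{itemize}
A representative of (E1) is a nontrivial element whose centralizer is in the class. Note that (E3) includes real elements. We can write $Z$ and $Z'$ as the centralizers of tuples $a$ and $b$, using a generating tuple of $\G$ for the trivial group. Then
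\begin{equation}\label{code}
ZxZ' \text{ is interdefinable over } a,b \text{ with the conjugacy class of the tuple } (a,xbx^{-1}).
\end{equation}

\begin{lemma}\label{Steps}
A representative of a basic imaginary $\varepsilon$ can be found as follows. Start with $A=\G$. At each step, take a certain imaginary which is elementary over $A$ and definable from $A$ and $\varepsilon$, and add an arbitrary representative of it to $A$. After boundedly many steps, $\varepsilon$ has a representative whose entries are words in $A$. For a given sort, only finitely many formulas and words are involved.
\end{lemma}

\begin{proof}
For each centralizer occurring in $\varepsilon$, use (E1) to obtain a parameter conjugate to one of its nontrivial elements. That element is unique, by malnormality. List these elements, and the blocks which are single elements, as $y_1,\dots,y_l$.

Suppose $\varepsilon$ is taken up to conjugation. We may assume $y_1\neq 1$, and by (E2) we may conjugate so that $y_1$ is a parameter. If some $y_i$ does not commute with $y_1$, use (E2) to write $y_i=xzx^{-1}$ with $z$ a parameter. Then $C(y_1)xC(z)$ is determined, so by (E3) we may conjugate by $C(y_1)$ to make $x$ a parameter. No further conjugation is then possible. If all the $y_i$ commute with $y_1$, we remain free to conjugate by $C(y_1)$.

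In all cases the $y_i$ are now determined, and we add them to $A$. For each remaining entry $x$, in a block with centralizers $C(a),C(b)$, add a representative $x^0$ of $C(a)xC(b)$. Write $x=tx^0t'$ with $t\in C(a)$ and $t'\in C(b)$, taking $t'=1$ if $x^0$ conjugates $C(b)$ to $C(a)$. This expression is unique. So $\varepsilon$ corresponds to the class of the tuple of all $t,t'$ in a product of groups of the form $C^n/BC^{n'}$, with $C$ a centralizer and $B$ an integer matrix. By the Smith normal form, such a group is a product of copies of $C$ and of groups $C/C^m$. We finish with (E3) and (E4).
\end{proof}

\subsection{Envelopes}

Let $K$ be a finitely generated group containing $\G$ and a tuple $q$, and let $q_0$ be a tuple in $\G$. A \emph{specialization} over $q_0$ is a homomorphism $K\to\G$ fixing $\G$ and sending $q$ to $q_0$.

A \emph{graded completion} is such a group $K$, built from a rigid or solid base $B\supseteq\gen{\G,q}$ by adding free factors, surface floors and abelian floors. (A terminal free factor which comes with an embedding in $\G$ is regarded as a subgroup of a conjugate of $\G$ by a new free letter.) The base has a finite list of finitely generated subgroups: $B$ itself in the rigid case, and the rigid vertex groups and edge groups of the graded JSJ decomposition in the solid case. Two specializations of $B$ are in the same \emph{family} if they are conjugate on each subgroup in the list. A family is \emph{exceptional} (rigid or strictly solid) if none of its members factors through one of the finitely many maximal flexible quotients of $B$; see \cite[Section 1]{Sel05}. A \emph{fibre} is the set of specializations of $K$ whose restriction to $B$ lies in a given exceptional family.

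A \emph{closure} of a tower $T$ over $\G$ is obtained by amalgamating $T$ with finite index free abelian overgroups of its abelian floors. These floors are malnormal and pairwise non-conjugate in $T$. We use test sequences only through the following statements.

\begin{fact}[Sela]\label{Env}\
\begin{enumerate}
\item[(i)] The number of exceptional families of $B$ over $q_0$ is bounded independently of $q_0$.
\item[(ii)] For every definable set $L(p,q)$ there are finitely many graded completions, each containing a tuple $p$, with the following property. If $(p_0,q_0)\in L$, some fibre over $q_0$ contains both a specialization sending $p$ to $p_0$ and a test sequence sending $p$ into $L(\G,q_0)$.

The members of this fibre factor through a map from $K$ to a tower $T$ over $\G$, and the sequence is a test sequence for $T$. Each abelian floor of $T$ is attached along a subgroup containing the nontrivial image of an element of a fixed finite set $\Pi\subseteq K$, the pegs of the completion and of its base.
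\item[(iii)] Suppose that a finite system of equations with coefficients in a tower $T$ becomes solvable in $\G$ under infinitely many terms of a test sequence. Then it is solvable in a closure of $T$ to which infinitely many of these terms extend.
\end{enumerate}
\end{fact}

For (i) see \cite[Theorems 2.5 and 2.9]{Sel05}, and for (ii) see \cite[Definition 1.4 and Theorem 1.5]{SelIX}. Part (iii) is the test sequence form of the generalized Merzlyakov theorem \cite{Sel03}. For the hyperbolic case see \cite{Sel09,Sel12,Hei}.

For $u\in\G\setminus\{1\}$ let $\G_u=\gen{\G,t\mid [t,C(u)]=1}$. Let $\theta:K\to\G_u$ be a homomorphism fixing $\G$ and sending $q$ to $q_0$. Substituting $c\in C(u)$ for $t$ gives a specialization $\theta_c$. We call $(\theta_c)_{c\in C(u)}$ a \emph{line}. A set of specializations is \emph{line-closed} if it contains every line that it meets.

\begin{lemma}\label{Lines}
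Fibres are line-closed.
\end{lemma}

\begin{proof}
After reparametrizing, suppose $\theta_1$ lies in the fibre. Let $u$ generate $C(u)$, so that $t\mapsto u^{n!}$ is a test sequence for $\G_u$. That the family of $\theta_c$ is not exceptional is a finite disjunction of Diophantine conditions on $c$. Suppose it holds for infinitely many $c=u^{n!}$, and apply Fact \ref{Env}(iii). The integers $k$ for which $t\mapsto u^k$ extends to the resulting closure form a coset of a nonzero subgroup of $\Z$. This coset contains infinitely many factorials, so it contains $0$. Then the family of $\theta_1$ is not exceptional, a contradiction.

By Fact \ref{Env}(i), infinitely many $\theta_c$ therefore lie in one family. If an element of $\G_u$ is not conjugate into $\G$, the translation length of its image tends to infinity with $c$, by the big powers property. So for each subgroup $B'$ in the list, every element of $\theta(B')$ is conjugate into $\G$. Applying Serre's lemma to the splitting $\G_u=\G*_{C(u)}(C(u)\times\gen t)$, we see that $\theta(B')$ is conjugate into $\G$. Hence all the $\theta_c$ lie in the same family.
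\end{proof}

\begin{proposition}\label{Finite}
Let $E$ be either conjugacy of tuples, or the relation on nontrivial elements of having conjugate centralizers. For every definable $L(p,q)$ there are a number $n$ and finitely many pairs $(K,w)$, with $w$ a tuple in $K$, such that the following holds whenever $L(\G,q_0)$ is a finite union of $E$-classes. There are at most $n$ classes, and for each of them there are a pair $(K,w)$ and a nonempty line-closed set of specializations of $K$ over $q_0$, all of which send $w$ into that class.
\end{proposition}

\begin{proof}
Let $p_0\in L(\G,q_0)$, and take a fibre and a tower $T$ as in Fact \ref{Env}(ii). Infinitely many terms of the test sequence send $p$ into the class of a single $a$. By Fact \ref{Env}(iii), in some closure of $T$ the tuple $p$ is conjugate to $a$, respectively to an element commuting with $a$. The closure is an amalgam of $T$ with abelian groups along malnormal subgroups of $T$, so the same holds in $T$.

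In the first case, every member of the fibre sends $p$ to a conjugate of $a$. So $p_0$ is conjugate to $a$, and we take $w=p$.

In the second case, every member of the fibre sends $p$ into a conjugate of $C(a)$, so again $p_0$ is in the class of $a$. If $C_T(a)=C_\G(a)$, then $p$ is conjugate in $T$ to a constant, which is nontrivial because $p_0\neq1$. We take $w=p$. Otherwise an abelian floor is attached along a conjugate of $C_\G(a)$, and we take for $w$ the corresponding element of $\Pi$.

The fibre is line-closed by Lemma \ref{Lines}. The fibre and $w$ determine the class, so Fact \ref{Env}(i) bounds the number of classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NFCP}]
By stability and \cite[Theorem II.4.4]{She}, it suffices to bound the sizes of the finite members of any definable family of subsets of a sort of $\G^{eq}$. Fact \ref{Elim} reduces this to basic imaginaries, and Lemma \ref{Steps} to elementary ones. Case (E4) is trivial, and the others follow from Proposition \ref{Finite} and (\ref{code}).
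\end{proof}

\subsection{Two independent models}\label{Pair}

Fix a free group $F$ of finite rank and an epimorphism $\pi:F\to\G$, and give both groups their word metrics. Let $\mathfrak A$ be the structure with sorts $\G,F,\Z$ and all relations. Let $\mathfrak A'$ be an $\aleph_1$-saturated elementary extension, and add a predicate for $\mathfrak A$, whose elements we call \emph{small}. Choose elementary extensions of pairs
$$(\mathfrak A',\mathfrak A)\prec(M_1,M_0)\prec(\M,M_2),$$
the first $\kappa$-saturated for a large $\kappa$, and the second $|M_1|^+$-saturated.

We use the same letters for the $\G$-sorts of these structures, and write $\Phi_1,\Phi_2,\Phi$ for the $F$-sorts of $M_1,M_2,\M$. Sets definable in the language of $\mathfrak A$ are called \emph{internal}, and statements about $\mathfrak A$ transfer to internal objects. The words type, definable, algebraic and independent always refer to the language of groups.

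All four inclusions $M_0\subseteq M_i\subseteq\M$ are elementary in the language of $\mathfrak A$, and $M_1\cap M_2=M_0$. The small natural numbers form an initial segment, and a group element is small exactly when its length is. Since the extension of pairs is elementary, $\tp(M_2/M_1)$ is finitely satisfiable in $M_0$. So $M_1$ and $M_2$ are independent over $M_0$.

\begin{lemma}\label{Belle}
For $i=1,2$ and any finite tuple $a$ in $M_i$, every type over $M_0a$ is realized in $M_i$.
\end{lemma}

\begin{proof}
For $M_2$ this is saturation. For $M_1$ we use the argument of \cite{Poi}. By stability, the $\varphi$-part of the type has the form $\{\varphi(x,a,y)\leftrightarrow\psi(y,d): y\text{ small}\}$ with $d$ small. By Theorem \ref{NFCP} there is $k$ such that, in $(\mathfrak A',\mathfrak A)$, any set of this form whose $k$-element subsets are consistent is realized. This is a first order statement about the pair, so it holds in $(M_1,M_0)$. The same applies to any finite set of formulas, and we conclude by saturation of the pair.
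\end{proof}

From now on $N$ is the subgroup $\gen{M_1,M_2}$ of $\M$.

\section{Solving equations in $N$}\label{Closed}

In this section we prove the following. Lines and specializations in $\M$ are understood by transfer.

\begin{theorem}\label{Meet}
Let $q_0$ be a tuple from $M_1\cup M_2$. Every nonempty internal line-closed set of specializations $K\to\M$ over $q_0$ has a member with image in $N$.
\end{theorem}

\begin{corollary}\label{Nclosed}
A finite system of equations over $N$ which is solvable in $\M$ is solvable in $N$. Every imaginary of type (E1), (E2) or (E3) over $N$ which is algebraic over $N$ has a representative in $N$. In particular $N$ contains every element of $\M$ algebraic over it.
\end{corollary}

\begin{proof}
The set of all solutions of a system is line-closed, which gives the first claim. Theorem \ref{Meet} and the transfer of Proposition \ref{Finite} deal with (E1) and with conjugacy classes of tuples. For (E3), take a representative $(a',b')$ in $N$ of the conjugacy class in (\ref{code}). By the first claim there are $y,z\in N$ with $a'=yay^{-1}$ and $b'=zbz^{-1}$. Then $y^{-1}z\in ZxZ'$.
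\end{proof}

We work first in the nonstandard free group $\Phi$, and return to $\G$ at the end.

\subsection{Tame subgroups}

We regard $\Phi$ as the vertex set of its Cayley tree, and write $\ell(u)$ for the translation length of $u$. For natural numbers of $\M$, write $x\preceq y$ if $x\leq ny$ for some standard $n$, write $x\asymp y$ if $x\preceq y\preceq x$, and write $x\ll y$ if $nx<y$ for all standard $n$.

A \emph{root} is an element generating its centralizer in the internal sense. Recall that $u$ and $v$ commute if their axes share a segment of length $\ell(u)+\ell(v)$. A segment $I$ is \emph{periodic} if it lies on the axis of a root $r$ with $\ell(r)\ll|I|$. Then $r$ is unique up to inversion, and we call it the \emph{period} of $I$. A segment containing three fundamental domains of a root $r$, and of length $\preceq\ell(r)$, is not periodic.

\begin{definition}
A group $R$ with $F\leq R\leq\Phi$ is \emph{tame} if:
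\begin{itemize}
\item[(T1)] the longest common prefix of two elements of $R$ lies in $R$;
\item[(T2)] if $u\in R$ and $[1,u]$ contains a periodic segment of length $\asymp|u|$, its period lies in $R$;
\item[(T3)] if $u,v\in R$, $g\in\Phi$, and $I=[1,u]\cap g[1,v]$ is nondegenerate with $|I|\asymp|u|+|v|$, then $g\in R$ or $I$ is periodic;
\item[(T4)] if $t^m\in R$ for a standard $m\geq1$, then $t\in R$.
\end{itemize}
It is \emph{closed} if moreover $C(r)\subseteq R$ for all nontrivial $r\in R$.
\end{definition}

We record some consequences. By (T1), $R$ contains the median of any three of its points. So for $r\neq1$ and $y$ in $R$, it contains the projection of $y$ to the axis of $r$, which is the median of $y,ry,r^{-1}y$. In particular cyclic reduction can be carried out in $R$.

Given (T1) and (T2), it suffices in (T3) to know that $g\in R$ or $I$ has a periodic subsegment of length $\asymp|I|$. Indeed, the period $r$ of this subsegment lies in $R\cap gRg^{-1}$. If $I$ leaves the axis of $r$, the point where it does so is the projection of $1$ or $u$, and also of $g$ or $gv$. So it lies in $R\cap gR$, and $g\in R$.

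Conditions (T1)--(T3) imply that $R$ contains the root $r$ of each nontrivial $u\in R$. Take $u=r^j$ cyclically reduced, and use (T2) if $j$ is nonstandard, or (T3) for $[1,u^4]\cap r[1,u^4]$ if $j$ is standard. They also imply
\begin{equation}\label{conj}
r\in R\setminus\{1\}\ \text{ and }\ g^{-1}rg\in R\quad\Longrightarrow\quad g\in C(r)R.
\end{equation}
To see this, we may assume that $r$ and $g^{-1}rg$ are cyclically reduced roots. Then $g$ lies on the axis of $r$. Choose $j$ with $|r^{-j}g|\leq|r|$. By (T3), applied to the fourth powers of the two roots, $r^{-j}g\in R$. When $g\in R$ this shows that $r^j\in R$. Hence, for a root $r\in R$,
\begin{equation}\label{far}
\text{points of $R$ and $tR$ on the axis of $r$ are at distance $\gg\ell(r)$ if $t\in C(r)\setminus R$.}
\end{equation}
By (\ref{conj}) and (T2), a closed subgroup is malnormal, and for it the conclusion of (T3) is always $g\in R$.

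To verify (T1) we use the following remark. Suppose we have a set of \emph{pieces} in $\Phi$ such that the inverse of a piece is a reduced product of pieces, and such that $p$, $p^{-1}u$ and $p^{-1}v$ are pieces whenever $p$ is the longest common prefix of pieces $u,v$. By induction on the number of pieces, the longest common prefix of two reduced products of pieces is such a product, and so are the two remainders. So these products form a group satisfying (T1).

\begin{lemma}\label{R0}
The group $R_0=\gen{\Phi_1,\Phi_2}$ is tame.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of integers at small distance from an integer of $M_1$. It is a pure subgroup of the integers of $\M$. We claim that for $m,m'\in\Phi_1$ and $s\in\Phi_2$, the length $d(s)$ of the longest common prefix of $m$ and $sm'$ lies in $\Lambda$.

Work first in $(\mathfrak A',\mathfrak A)$. We may assume that $m,m'$ are not small, so they determine ends $\xi,\xi'$ of $F$. For $s\in F$, the number $d(s)$ is small unless $s\xi'=\xi$. This happens for at most one $s$, or else for all $s$ in a coset $\gen r s_0$, where $\xi$ is an end of the axis of $r$. In the latter case let $x,x'$ be the projections of $m,s_0m'$ to this axis. For all $n$ except possibly one we have $x\neq r^nx'$, and then $d(r^ns_0)$ is at small distance from $\min(|x|,|x'|)$. So for all $m,m'$ there are two numbers such that, for every small $s$, $d(s)$ is at small distance from $0$ or from one of them. This statement holds in $(M_1,M_0)$, and with the same two numbers in $(\M,M_2)$. The claim follows.

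Take as pieces the elements of $\Phi_2\Phi_1\Phi_2$. A prefix of a piece whose length lies in $\Lambda$ is a piece, and so is the remainder. By the claim, the longest common prefix of two pieces has length in $\Lambda$. This gives (T1). It also shows that elements of $R_0$ have length in $\Lambda$, and that $R_0$ contains their prefixes with length in $\Lambda$. Now (T4) follows by cyclic reduction and purity of $\Lambda$.

Conditions (T2) and (T3) are clear when the segment in question has small length, since then the period, or $g$, is small. Otherwise, pass to a subsegment of comparable length and translate by $R_0$. We may then assume that $u,v\in\Phi_1$. Shrinking again, we get a subsegment $J\subseteq[1,u]$ of comparable length with endpoints in $\Phi_1$. If $J$ is periodic, its period is internally definable from $J$, so lies in $\Phi_1$. This gives (T2). The set of $g$ with $J\subseteq g[1,v]$ is internal over $M_1$. If it is finite, it lies in $\Phi_1$. If it is infinite, the word labelling $J$ has two occurrences in $v$ or $v^{-1}$ at distance $\ll|J|$, so $J$ is periodic. This gives (T3).
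\end{proof}

The next lemma is an analogue of the construction of regular length functions on centralizer extensions in \cite{MRS}.

\begin{lemma}\label{Ext}
Let $R$ be tame and $1\neq r\in R$. Then $R^+=\gen{R,C(r)}$ is tame, and $R^+=R*_{C_R(r)}C(r)$.
\end{lemma}

\begin{proof}
We may assume that $r$ is a cyclically reduced root. Let $A$ be its axis. Consider a reduced word $n_0t_1n_1\cdots t_kn_k$ in the amalgam, with $k\geq1$, and the lines $A_i=n_0t_1\cdots n_{i-1}A$. Consecutive lines are distinct, so the projection of either to the other has diameter at most $2|r|$. By (\ref{far}), the projections of $A_{i-1}$ and $A_{i+1}$ to $A_i$ are at distance $\gg|r|$. The same holds at the two ends, with $1$ and the value of the word in place of $A_0$ and $A_{k+1}$. So the word is nontrivial, and $R^+$ is the amalgam.

Take as pieces the elements of $C(r')R$, where $r'$ ranges over the cyclically reduced $R$-conjugates of $r$. The geodesic from $1$ to a piece $tn$ runs along the axis of $r'$ to a point of $tR$, and then joins two points of $tR$. If the piece is not in $R$, the first part has length $\gg|r|$ by (\ref{far}). The inverse of a piece is thus a reduced product of two pieces.

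Consider two pieces with longest common prefix $p$. Suppose they lie in the same set $C(r')R$. Then $p$ is either a point of $C(r')R$ on the axis of $r'$, or the median of three points of a coset $tR$ containing both pieces. Otherwise neither piece is in $R$, and they start along distinct axes. Then $p$ is the longest common prefix of $r'^{\pm3}$ and $r''^{\pm3}$ for the two conjugates $r',r''$, so it lies in $R$ and on both axes. In each case $p$ and the two remainders are pieces. This gives (T1).

A geodesic between points of $R^+$ is a finite concatenation of $R^+$-translates of two kinds of segments: those with endpoints in $R$, and those on $A$ with endpoints in $C(r)R$. By (\ref{far}), a segment of the second kind is periodic with period $r$, or is a translate of one of the first kind. So (T2) and the weak form of (T3) follow from the same properties of $R$, by passing to a subsegment of comparable length.

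Finally let $1\neq t^m\in R^+$. The root $z$ of $t$ lies in $R^+$. If $z$ is hyperbolic in the amalgam, then $C_{R^+}(z)$ is cyclic, generated by $z$, so $t\in\gen z$. If $z$ is conjugate in $R^+$ into $C(r)$, then so is $t$. Otherwise we may assume that $z\in R$ and $C_{R^+}(z)=C_R(z)$, and then (T4) for $R$ applies.
\end{proof}

\subsection{Deforming homomorphisms}

Let $G$ be a finitely generated group and $\cP$ a finite family of finitely generated subgroups. A \emph{$\cP$-line} is given by a root $r\in F$ and a homomorphism $\theta:G\to\gen{F,t\mid[t,r]=1}$ such that each $\theta(P)$, $P\in\cP$, is conjugate into $F$. Its points are the homomorphisms $\theta_n:G\to F$ obtained by setting $t=r^n$. Write $h\approx_\cP h'$ if $h$ and $h'$ are joined by a finite chain of $\cP$-lines. Equivalent homomorphisms are conjugate on each $P\in\cP$. Conjugating $h$, or precomposing it with a Dehn twist or generalized Dehn twist of an abelian splitting relative to $\cP$, gives an equivalent homomorphism. By transfer, $\approx_\cP$ is an internal equivalence relation on homomorphisms $G\to\Phi$.

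\begin{lemma}\label{Vertex}
Let $G$ be the fundamental group of a finite graph of groups with finitely generated vertex and edge groups, in which each member of $\cP$ is conjugate into a chosen vertex group. Let $V$ be a vertex group, and let $\mathcal Q$ consist of its incident edge groups and the conjugates of members of $\cP$ assigned to it. If $h|_V\approx_{\mathcal Q}k$, then $h\approx_\cP h'$ for some $h'$ which is conjugate to $k$ on $V$ and to $h$ on every other vertex group.
\end{lemma}

\begin{proof}
Let $\theta$ be a $\mathcal Q$-line with $\theta_0=h|_V$. On each incident edge group, $\theta$ is the conjugate of $h$ by an element which becomes trivial when $t=1$. Inserting these elements on the edges extends $\theta$ to a $\cP$-line through $h$. Iterate and transfer.
\end{proof}

We need the following standard results. Finitely generated subgroups of $\Phi$ are limit groups. Limit groups are finitely presented, and there is no infinite sequence of proper epimorphisms between them \cite{Sel01}.

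Let $h:L\to\Phi$ be injective, and suppose that the maximal length $\lambda$ of the image of a generator is nonstandard. The points of $\Phi$ of length $\preceq\lambda$, modulo distances $\ll\lambda$, form a real tree $\mathcal C$ on which $L$ acts. An element $g$ is hyperbolic in $\mathcal C$ exactly when $\ell(h(g))\asymp\lambda$.

\begin{fact}\label{Trees}\
\begin{enumerate}
\item[(i)] Suppose that $L$ is non-abelian and freely indecomposable relative to $\cP$, and that $h$ minimizes $\lambda$ in its $\approx_\cP$-class. Then some member of $\cP$ fixes no point of $\mathcal C$.
\item[(ii)] A nontrivial minimal action of a finitely presented group on a real tree is a strong limit of geometric actions of the same group. A geometric tree has an equivariant transverse covering by subtrees, each of which is indecomposable or is an arc with no branch point in its interior.
\item[(iii)] Let a finitely presented group act on a simplicial tree $S$, with finitely many given finitely generated elliptic subgroups. Then it acts cocompactly on a tree mapping equivariantly to $S$, with finitely generated vertex and edge stabilizers, in which these subgroups are still elliptic.
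\end{enumerate}
\end{fact}

Part (i) is the relative shortening argument \cite{RS94}, \cite[Sections 5, 9 and 12]{Sel01}, applied to a sequence of shortest homomorphisms to $F$ approximating $h$. Part (ii) is \cite[Theorem 3.7]{LP} and \cite[Proposition 1.25]{Gui08}. Recall that a subtree is \emph{indecomposable} if, given arcs $I,J$ in it, $J$ is covered by finitely many translates of $I$ with consecutive ones sharing an arc. Part (iii) is Dunwoody's resolution \cite[Chapter VI]{DD}.

Our induction terminates because of the following lemma. The use of valuations goes back to Remeslennikov \cite{Rem}.

\begin{lemma}\label{Scales}
If a $k$-generated subgroup of $\Phi$ contains elements with $\ell(g_1)\gg\dots\gg\ell(g_d)>0$, then $d\leq4k+1$.
\end{lemma}

\begin{proof}
Embed $F$ in $SL_2(\mathbb Q)$ as a $p$-adic Schottky group. Then $\ell(g)$ and $-v_p(\operatorname{tr}g)$ are comparable, uniformly in $g\neq1$. After transfer, the subgroup lies in $SL_2$ of a valued field generated by $4k$ elements over $\mathbb Q$. By Abhyankar's inequality its value group has rational rank at most $4k+1$. The values of the traces of $g_1,\dots,g_d$ are linearly independent.
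\end{proof}

\begin{proposition}\label{Deform}
Let $R$ be closed, and call a subgroup of $\Phi$ \emph{good} if it is conjugate into $R$. Let $h:G\to\Phi$ be such that $h(P)$ is good for all $P\in\cP$. Then $h\approx_\cP h'$ for some $h'$ with good image.
\end{proposition}

\begin{proof}
We first note that it suffices to make the vertex groups good, in any decomposition as in Lemma \ref{Vertex}. Indeed, conjugate at each vertex so that all vertex groups map into $R$. If an edge group has nontrivial image, the element attached to that edge lies in $R$ by malnormality. If it has trivial image, we move that element to $1$ along a line.

We prove the following by induction on $d$, for all $(G,\cP,h)$.
\begin{quote}
$(*_d)$ There is $h'\approx_\cP h$ such that either $h'(G)$ is good, or $h'(G)$ contains elements with $\ell(g_1)\gg\dots\gg\ell(g_d)>0$ and $\ell(g_1)\preceq\ell(h(p))$ for some $p\in\bigcup\cP$.
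\end{quote}
For $d=0$ the second alternative is regarded as true. For large $d$ it is impossible by Lemma \ref{Scales}, so the proposition will follow. Let $d\geq1$.

\emph{Step 1: reductions.} Choose $h$ with maximal kernel in its class, and replace $G$ by $G/\ker h$. Now every homomorphism equivalent to $h$ is injective. By Lemma \ref{Vertex} and the first paragraph, it suffices to prove $(*_d)$ for each factor of a Grushko decomposition relative to $\cP$. These factors inherit the injectivity property. So assume that $G$ is freely indecomposable relative to $\cP$.

Suppose $G$ is abelian. If some member of $\cP$ is nontrivial, then $h(G)$ is good because $R$ is closed. Otherwise $h$ is equivalent to the trivial homomorphism. So assume that $G$ is non-abelian, and choose $h$ to minimize $\lambda$. If $\lambda$ is standard, then $h(G)\leq F\leq R$. Otherwise, by Fact \ref{Trees}(i), some $p\in\bigcup\cP$ is hyperbolic in $\mathcal C$.

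\emph{Step 2: a splitting.} For a coset $gR$, let $Y_{gR}\subseteq\mathcal C$ be the convex hull of its points of length $\preceq\lambda$. Since $R$ is closed, (T3) shows that the subtrees of two distinct cosets share no arc.

Let $P\in\cP$ be non-elliptic, with $h(P)\leq g_PRg_P^{-1}$, and let $z\in h(P)$ be hyperbolic in $\mathcal C$. The axis of $z$ contains a point of $g_PR$. As $C(z)$ preserves $g_PR$, it contains such a point of length $\preceq\lambda$. So $Y_{g_PR}$ is nonempty and $P$-invariant, and contains the minimal subtree of $P$.

Apply Fact \ref{Trees}(ii) to the minimal $G$-subtree of $\mathcal C$. We get a geometric $G$-tree $T$ and an equivariant map $f:T\to\mathcal C$ collapsing no arc. By strong convergence we may assume that the elliptic members of $\cP$ are elliptic in $T$, and that for the others $f$ maps the minimal subtree $T_P\subseteq T$ into $Y_{g_PR}$.

Say that a member $U$ of the transverse covering of $T$ has \emph{label} $gR$ if $f(U)\subseteq Y_{gR}$. A label is unique if it exists, and labels are equivariant. If $U$ shares an arc $I$ with $T_P$, then it has label $g_PR$. Indeed, if $U$ is an arc with no interior branch point, then $U\subseteq T_P$. If $U$ is indecomposable, any arc of $U$ containing $I$ is covered by a chain of overlapping translates of $I$. Each of them maps into some $Y_{gR}$, and the overlaps force all these cosets to equal $g_PR$.

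Call a maximal connected union of members with the same label a \emph{region}. The stabilizer of a region preserves its label, so has good image. Each non-elliptic $P$ stabilizes a region. The regions and the unlabelled members form a transverse covering. Take its skeleton \cite[Section 4]{Gui04}, the bipartite tree whose vertices are the subtrees of the covering and the points where they meet. Collapse the edges not adjacent to a region, and call the result $S$. Every member of $\cP$ is elliptic in $S$. Every edge stabilizer of $S$ has good image and fixes a point of $\mathcal C$.

Apply Fact \ref{Trees}(iii) to $S$. After subdividing, and collapsing the edges that map to points, we obtain a decomposition of $G$ as in Lemma \ref{Vertex}. The vertex groups lying over regions have good image. For any other vertex group $V$, the members of the family $\mathcal Q$ have good image and are elliptic in $\mathcal C$.

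\emph{Step 3: induction.} Apply $(*_{d-1})$ to each such $(V,\mathcal Q)$ in turn, and extend by Lemma \ref{Vertex}. If the first alternative always occurs, all vertex groups become good and we are done. Otherwise we get $d-1$ elements as in the second alternative, with translation lengths $\ll\lambda$. The conjugacy class of $h(p)$ has not changed, and $\ell(h(p))\asymp\lambda$. Adding the image of $p$ to the list gives $(*_d)$.
\end{proof}

\subsection{Back to $\G$}

We use the canonical representatives of Rips and Sela.

\begin{fact}[\cite{RS95}]\label{Can}
For every $n$ there are a finite set $\Delta\subseteq F$ and finitely many set-theoretic sections of $\pi$ with the following property. Given $n$ triples $(g_1,g_2,g_3)$ in $\G$ with product $1$, there is one of these sections, $g\mapsto\tilde g$, such that for each triple
$$\tilde g_i=y_ic_iy_{i+1}^{-1}\qquad(i\in\Z/3\Z)$$
for some $y_i\in F$ and $c_i\in\Delta$ with $\pi(c_1c_2c_3)=1$.
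\end{fact}

\begin{proof}[Proof of Theorem \ref{Meet}]
Let $\mathcal S$ be the given set. Since $\G$ is equationally Noetherian \cite{Sel09}, specializations of $K$ are the solutions of a finite system of equations $z_iz_jz_k=1$, in which some unknowns have prescribed values in $M_1\cup M_2$. Since $\G_u$ is residually $\G$, the same system describes lines.

Apply Fact \ref{Can} to a member of $\mathcal S$. Let $G$ be generated by $F$, a letter $\tilde z$ for each unknown, and letters $y_i$ for each equation, subject to the resulting relations. We obtain $h:G\to\Phi$ fixing $F$. Let $P$ be generated by $F$ and the letters of the prescribed unknowns, and let $\cP=\{P\}$. The sections belong to the language of $\mathfrak A$, so $h(P)\leq R_0$.

Any homomorphism $G\to\Phi$ agreeing with $h$ on $P$ gives a specialization of $K$, through $\pi$. A $\cP$-line through a conjugate of such a homomorphism can be conjugated so that it agrees with $h$ on $P$. It then projects into a line of specializations, or to a single point. By internal induction along chains, every $h'\approx_\cP h$ with $h'|_P=h|_P$ projects into $\mathcal S$. It remains to find such an $h'$ with image in $R_0$, since $\pi(R_0)=N$.

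Starting from $R_0$, adjoin one centralizer at a time, taking unions at limit stages. By Lemmas \ref{R0} and \ref{Ext} we get a chain of tame groups $R_\alpha$ ending in a closed group $R$. Proposition \ref{Deform} gives $h'$ with good image, and we conjugate it to agree with $h$ on $P$. Its image contains $F$, so lies in $R$ by malnormality.

Choose such an $h'$ with image in $R_\alpha$ for $\alpha$ minimal. As $G$ is finitely generated, $\alpha$ is not a limit ordinal. Suppose $\alpha=\beta+1$. By Lemma \ref{Ext} and (T4), the image lies in a subgroup $R_\beta*_C(C\times\Z^n)$, where $C$ is a centralizer in $R_\beta$. Sending the basis elements of $\Z^n$ to $1$, one at a time, moves $h'$ along $\cP$-lines without changing it on $P$. The new image lies in $R_\beta$, a contradiction. So $\alpha=0$.
\end{proof}

\section{Normal forms in $N$}\label{Normal}

For $r\in M_0\setminus\{1\}$ write $C_i(r)=C(r)\cap M_i$. Choose $\Omega\subseteq M_0\setminus\{1\}$ so that the groups $C_0(r)$, $r\in\Omega$, represent the conjugacy classes of centralizers of $M_0$, each exactly once. Put
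$$J=\gen{M_0,\ C_2(r):r\in\Omega},\qquad N_1=\gen{M_1,J}.$$
Call a nontrivial element of $N$ \emph{mixed} if it is not conjugate in $\M$ into $M_1$, into $M_2$, or into any $C(r)$ with $r\in\Omega$.

We will use two remarks. Since $M_0$ is an elementary substructure, if $r,r'\in M_0\setminus\{1\}$ and $sC(r')s^{-1}=C(r)$, then $s\in C(r)M_0$. Also
\begin{equation}\label{rigid}
t\in C(r)\setminus M_0\ \text{ and }\ z,\,t^{-1}zt\in M_0\quad\Longrightarrow\quad z\in C(r),
\end{equation}
since otherwise $t$ would be determined by its action on $r$ and $z$.

\begin{proposition}\label{Amalgam}\
\begin{enumerate}
\item[(i)] For $r\in\Omega$ we have $C_N(r)=C_1(r)C_2(r)$.
\item[(ii)] $N_1$ is the amalgam of $M_1$ with the groups $C_N(r)$, $r\in\Omega$, along the $C_1(r)$. Likewise $J$ is the amalgam of $M_0$ with the $C_2(r)$ along the $C_0(r)$.
\item[(iii)] $N=N_1*_JM_2$.
\item[(iv)] The centralizer in $N$ of a mixed element is cyclic.
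\end{enumerate}
\end{proposition}

\begin{proof}
Measure distances in $\M$ modulo small integers. As the hyperbolicity constant is small, we obtain a tree over an ordered abelian group. The group $\M$ acts on it, and the base point $o$ has stabilizer $M_2$. For $m\in M_1\setminus M_0$, let $[m]$ be the germ at $o$ of the segment $[o,mo]$.

For $r\in M_0\setminus\{1\}$, the fixed subtree $\Fix(r)$ is $C(r)o$. If $m\in M_1$ and $mo\in\Fix(r)$, then $m\in C_1(r)M_0$. For any $m\in M_1$, the projection of $mo$ to $\Fix(r)$ is $co$ for some $c\in C_1(r)$: take a point of $C(r)$ closest to $m$.

In $(\mathfrak A',\mathfrak A)$, elements which are not small determine points of $\partial\G$, and the stabilizer in $\G$ of such a point is trivial or a centralizer. Passing to $(M_1,M_0)$ and then to $(\M,M_2)$ gives:
\begin{quote}
(G) The stabilizer of $[m]$ in $M_2$ is trivial or is $C_2(r)$ with $r\in M_0$. If $s\in M_2$ and $s[m']=[m]$, then $s\in M_0$, or $s\in C_2(r)M_0$ for this $r$.
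\end{quote}

We begin with $J$. Suppose that a reduced word $\alpha_0t_1\alpha_1\cdots t_k\alpha_k$, with $k\geq1$, $\alpha_i\in M_0$ and $t_i\in C_2(r_i)\setminus M_0$, is trivial. By Lemma \ref{Belle} we may take the $t_i$ in $M_1\setminus M_0$ instead. The word then traces a closed path in the tree, which must backtrack at some $\alpha_i$. By (G), $r_i$ commutes with $\alpha_ir_{i+1}\alpha_i^{-1}$, so the word was not reduced. Hence $J$ is as claimed.

Let $\hat N$ be the quotient of $M_1*_{M_0}M_2$ by the relations $[C_1(r),C_2(r)]=1$. Write an element of $\hat N$ as $s_0m_1s_1\cdots m_ks_k$, with $m_i\in M_1$, $s_i\in M_2$ and $k$ minimal. We claim that the word can be chosen so that its path does not backtrack.

Suppose it backtracks at $s_i$, where $0<i<k$. By minimality $s_i\notin M_0$. By (G), after moving an element of $M_0$ into $m_{i+1}$, we have $s_i\in C_2(r)$, where $r$ fixes $[m_i^{-1}]$ and $[m_{i+1}]$. Neither $m_i^{-1}o$ nor $m_{i+1}o$ lies in $\Fix(r)$, since otherwise we could commute $s_i$ past an element of $C_1(r)$ and decrease $k$. Let $co$ be the projection of $m_{i+1}o$ to $\Fix(r)$, with $c\in C_1(r)$. Replace $m_i,m_{i+1}$ by $m_ic,\ c^{-1}m_{i+1}$. The germs at the far ends of these two segments are unchanged, and $r$ does not fix $[c^{-1}m_{i+1}]$. By (G) and (\ref{rigid}) there is no longer any backtracking at $s_i$. This proves the claim.

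If $k\geq1$, the element therefore moves $o$. If $k=0$, it lies in $M_2$. So $\hat N=N$. Now $\hat N$ is the pushout over $J$ of $M_2$ and the amalgam of $M_1$ with the groups $C_1(r)C_2(r)$. The group $J$ embeds in this amalgam, because reduced words remain reduced. So (ii) and (iii) follow once we have (i).

Let $u=s_0m_1\cdots m_ks_k$ commute with $r$, the word being without backtracking and $k\geq1$. Then $r$ fixes the whole path. By (G), $s_0\in C_2(r)M_0$. After moving the factor from $M_0$ into $m_1$, we have $m_1o\in\Fix(r)$, so $m_1\in C_1(r)M_0$. Induction on $k$ gives (i).

The same argument shows that if $u\in N\setminus M_2$ commutes with a nontrivial $z\in M_2$, then $z$ fixes a germ $s_0[m_1]$, so $u$ is conjugate into some $C(r)$. Hence a mixed element $u$ commutes with no nontrivial element conjugate into $M_2$. If $u$ is hyperbolic in the splitting (iii), then $C_N(u)$ acts freely on its axis and is cyclic. Otherwise we may assume $u\in N_1$. Then $u$ fixes only one vertex, so $C_N(u)\leq N_1$. Since $u$ is hyperbolic in the splitting (ii), and commutes with no nontrivial element of an edge group, $C_N(u)$ is again cyclic.
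\end{proof}

A \emph{cell} is either the $N$-conjugacy class of a mixed element, or a double coset $ZyZ'$ in $N$, where each of $Z,Z'$ is trivial or is $C_N(r)$ with $r\in\Omega$. We now describe a normal form for cells.

Let $\cT$ be the Bass--Serre tree of $N_1$, with vertices $v$ and $w_r$ stabilized by $M_1$ and $C_N(r)$. Let $\cT_J\subseteq\cT$ be the Bass--Serre tree of $J$. Since $C_N(r)=C_1(r)C_2(r)$, the subtree $\cT_J$ contains the whole star of each of its vertices of type $w$.

Represent a cell by a reduced word $n_0s_1n_1\cdots s_kn_k$, with $n_i\in N_1$ and $s_i\in M_2\setminus J$. For a conjugacy class take the word cyclically reduced, and read it cyclically. We call the $n_i$ \emph{links}. By the normal form and conjugacy theorems for amalgams, $k$ is determined by the cell. Moreover, up to cyclic permutation, each link is determined up to multiplication by a group $E$ on the left and a group $E'$ on the right. The group is $J$ on a side facing some $s_j$, which is multiplied by the inverse element, and it is $Z$ or $Z'$ on an outer side. The one exception is a conjugacy class with $k=0$. It is determined up to conjugacy in $N_1$, and we represent it by a cyclically reduced word for the splitting of $N_1$.

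Attach to the groups $J$, $C_N(r)$ and $1$ the subtrees $\cT_J$, $\{w_r\}$ and $\{v\}$ respectively. Let $Y,Y'$ be the subtrees attached to the two sides of a link $n$. There are two cases.
\begin{itemize}
\item The link is \emph{periodic} if $Y$ and $nY'$ share a vertex of type $w$. Using $E$ and $E'$, we arrange that this vertex is $w_r$ and that $n\in C_1(r)$.
\item Otherwise the link is \emph{rigid}. The bridge from $Y$ to $nY'$, which may be a single point, contains a vertex of type $v$. We arrange that the first and last such vertices are $v$ and $nv$. We then write $n$ as a reduced word $m_0t_1m_1\cdots t_lm_l$, with $m_j\in M_1$ and $t_j\in C_2(r_j)\setminus M_0$.
\end{itemize}
The result is a \emph{normal word} $W(m,x)$, where $m$ is a tuple in $M_1$ and $x$ is the tuple of all the \emph{letters} $s_i,t_j\in M_2$. Its \emph{shape} records the order and kinds of the letters and links, with the associated elements of $\Omega$.

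Being normal of a given shape amounts to conditions of two kinds. The letters satisfy $s_i\notin J$ and $t_j\in C(r_j)\setminus M_0$. The entries of $m$ lie in, or avoid, certain sets of the form $M_0$, $C(r)$, $M_0C(r)$, $C(r)M_0$ or $M_0C(r)M_0$. So \emph{normality is preserved if $m$ and $x$ are replaced by tuples of $M_1$ and $M_2$ with the same respective types over $M_0$}.

To a shape we associate two $M_0$-definable groups acting on tuples $x$ by left and right multiplications. The group $U$ has a factor $C(r)$ for each periodic link adjacent to some $s_i$. It acts by $(s_i,s_{i+1})\mapsto(s_it^{-1},ts_{i+1})$, or on the single adjacent letter for an outer link. Acting by $U(M_2)$ does not change the cell of $W(m,x)$. The group $D$ has:
\begin{itemize}
\item a factor $C(r_j)$ acting on each $t_j$;
\item a factor $\M$ acting on each side of an $s_i$ that faces a rigid link;
\item a factor $C(r)$ for each periodic link between letters $s_i$ and $s_{i+1}$, acting on the right of $s_i$.
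\end{itemize}
Thus $D$ is a subgroup of a Cartesian power of $\M$. The two actions commute, so $D$ acts on the imaginaries $\sigma=Ux$.

\begin{lemma}\label{Unique}
The imaginaries $\sigma$ of the normal words of a given shape for a given cell lie in finitely many $D(M_0)$-orbits. Each of them has trivial stabilizer in $D(M_0)$.
\end{lemma}

\begin{proof}
Compare two normal words. After one of finitely many cyclic permutations, corresponding links satisfy $n'=ene'$ with $e\in E$ and $e'\in E'$.

For a rigid link, $e$ carries one bridge to the other. So $e$ and $e'$ fix $v$ and lie in $M_1$. Those which lie in $J$ therefore lie in $M_0$. By uniqueness of reduced words in $N_1$, each $t_j$ is multiplied by an element of $C_1(r_j)\cap M_2=C_0(r_j)$. The same conclusion holds for a cyclically reduced word with $k=0$.

For a periodic link, $w_r$ is the only vertex of type $w$ in $Y\cap nY'$. This needs proof only when $Y=Y'=\cT_J$, in which case $n\in C_1(r)\setminus M_0$. If there were another, then after translating by $C_2(r)$ we would find one adjacent to $v$. It has the form $\alpha w_{r'}=n\alpha'w_{r'}$ with $\alpha,\alpha'\in M_0$. Then (\ref{rigid}) gives $\alpha r'\alpha^{-1}\in C(r)$, so this vertex is $w_r$ after all. It follows that $e$ and $e'$ fix $w_r$, so those which lie in $J$ lie in $C_2(r)$. If both lie in $J$, then $ee'=n'n^{-1}\in C_0(r)$.

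Altogether the two tuples of letters differ by an element of $D(M_0)U(M_2)$. This proves the first claim.

For the second, suppose $\delta x=ux$ with $\delta\in D(M_0)$ and $u\in U(M_2)$. The coordinates of $\delta$ acting on the $t_j$ are trivial. For each $s_i$ we get an equation $\alpha s_i=s_i\alpha'$, where each of $\alpha,\alpha'$ commutes with a nontrivial element of $M_0$. If $\alpha\neq1$, then $s_i\in C_2(r)M_0\subseteq J$ for some $r\in M_0$, which is false. So all these multipliers are trivial, and hence $u=1$ and $\delta=1$.
\end{proof}

\section{Interpretable groups}\label{Groups}

Let $H$ be a group interpretable over $M_0$, and let $H^0$ be its connected component. By Lemma \ref{Belle} there are realizations $g\in M_1^{eq}$ and $b\in M_2^{eq}$ of the generic type of $H^0$ over $M_0$. Their product $c=bg$ realizes the same type, and is independent over $M_0$ from each of $M_1$ and $M_2$.

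For $a\in H^0$, let $Q(a)$ be the group generated by $M_0$ and the elements $\rho(a)$, where $\rho$ ranges over all $M_0$-definable homomorphisms from finite index subgroups of $H$ to $\M$. Then $Q(c)\subseteq\dcl(M_0c)$, so $Q(c)\subseteq N$ by Corollary \ref{Nclosed}.

\begin{proposition}\label{Key}
Let $X\subseteq\M$ be definable over $M_0c$. Suppose that $X\cap N$ is a nonempty countable union of cells, which are either all conjugacy classes or all double cosets for the same groups $Z,Z'$. Then $X$ meets $Q(c)$.
\end{proposition}

\begin{proof}
Take a normal word $W(m,x)\in X$, with associated $U$, $D$ and $\sigma$. By Lemma \ref{Unique}, the imaginaries of all normal words of this shape in $X$ lie in a countable union $\Sigma$ of $D(M_0)$-orbits.

Let $\beta\in H^0(M_0)$. Let $x'$ be any tuple in $M_2$ with $(b\beta^{-1},x')\equiv_{M_0}(b,x)$. By Lemma \ref{Belle} such tuples exist, and there is $m'$ in $M_1$ with $(\beta g,m')\equiv_{M_0}(g,m)$. By independence and stationarity,
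$$(b\beta^{-1},x',\beta g,m')\equiv_{M_0}(b,x,g,m).$$
Since $(b\beta^{-1})(\beta g)=c$, the word $W(m',x')$ lies in $X$. It is normal, so $Ux'\in\Sigma$. Taking $\beta=1$, we see that $\tp(\sigma/M_0b)$ has at most $|M_0|$ realizations in $M_2^{eq}$. By saturation of $M_2$, it follows that $\sigma\in\acl^{eq}(M_0b)$.

Let $H\times D$ act by $(\beta,\delta)\cdot(b,\sigma)=(b\beta^{-1},\delta\sigma)$, and let $S$ be the stabilizer of $\tp(b,\sigma/M_0)$. By stability, $S$ is an intersection of definable subgroups, over a countable subset of $M_0$.

If $\beta,\beta'\in H^0(M_0)$ give imaginaries in the same $D(M_0)$-orbit, then $\beta'\beta^{-1}$ lies in the projection of $S$ to $H$. So this projection meets $H^0(M_0)$ in a subgroup of countable index. As $M_0$ is $\aleph_1$-saturated and $H^0$ is connected, the projection contains $H^0$.

If $(1,\delta)\in S(M_0)$, then all the $\delta^n\sigma$ are conjugates of $\sigma$ over $M_0b$. So a positive power of $\delta$ fixes $\sigma$. By Lemma \ref{Unique} this power is trivial, and $\delta=1$ since $\M$ is torsion-free. By compactness, $S$ is therefore contained in the graph of an $M_0$-definable homomorphism $\rho$ from a finite index subgroup of $H$ to $D$. For $\beta\in H^0(M_0)$ we have
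$$(b\beta^{-1},\rho(\beta)\sigma)\equiv_{M_0}(b,\sigma).$$

Put $\sigma_0=\rho(b)\sigma$. The last display gives $(b\beta^{-1},\sigma_0)\equiv_{M_0}(b,\sigma_0)$ for all $\beta\in H^0(M_0)$. By definability of types, the same holds for $\beta\in H^0$ generic over $M_0b$. Then $\sigma_0$ is algebraic over each of $M_0b$ and $M_0,b\beta^{-1}$. These are independent over $M_0$, so $\sigma_0\in M_0^{eq}$. Write $\sigma_0=Ux_0$ with $x_0$ in $M_0$. Then $\rho(b)^{-1}x_0\in U(M_2)x$, and hence
$$W(m,\rho(b)^{-1}x_0)\in X.$$

Write $X=X_c=X_{bg}$. By definability of $\tp(b/M_1)$, the last condition on $(g,m)$ is definable over $M_0$. By saturation of $M_0$, it is satisfied by some $(g_0,m_0)$ in $M_0$ with $g_0\in H^0$. Thus $X_{bg_0}$ meets $Q(b)=Q(bg_0)$. Since $bg_0\equiv_{M_0}c$, the set $X_c$ meets $Q(c)$.
\end{proof}

\begin{proposition}\label{Reps}
Every basic imaginary algebraic over $M_0c$ has a representative in $Q(c)$.
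\end{proposition}

\begin{proof}
Write $Q=Q(c)$. By Lemma \ref{Steps}, it suffices to treat imaginaries which are elementary over $Q$ and algebraic over $M_0c$. Those of types (E1)--(E3) have representatives in $N$, by Corollary \ref{Nclosed}. By the same corollary, a conjugacy class or a double coset which meets $N$ does so in a single conjugacy class or double coset of $N$.

We will apply Proposition \ref{Key} to the set $X$ of representatives of all the finitely many conjugates of the imaginary over $M_0c$. Since $Q\subseteq\dcl(M_0c)$, if one conjugate has a representative in $Q$, they all do.

\emph{Double cosets whose groups are trivial or $C(r)$, $r\in\Omega$.} Here $X\cap N$ is a finite union of cells, so Proposition \ref{Key} applies. In particular $Q$ contains all real elements algebraic over $M_0c$.

\emph{Type (E1).} Let $u\in N$ be a representative. If $u$ is not mixed, the class of $C(u)$ lies in $M_1^{eq}$ or $M_2^{eq}$. By independence it lies in $M_0^{eq}$, so it is the class of some $C(r)$. Otherwise the representatives in $N$ of the class, and of its conjugates, are all mixed. By Proposition \ref{Amalgam}(iv) they form countably many cells, and Proposition \ref{Key} applies.

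This also shows that if $1\neq u\in N$ and the class of $C(u)$ is algebraic over $M_0c$, then $u$ is mixed or conjugate into some $C(r)$.

\emph{Type (E2).} If the class meets some $C(r)$ nontrivially, it does so in a single element. That element is algebraic, so lies in $Q$. If the class is mixed, Proposition \ref{Key} applies.

\emph{Type (E3).} Consider a side with group $C(a)$, where $a\in Q$. Suppose $a$ is conjugate into $C(r)$. The coset of all $n$ with $n^{-1}an\in C(r)$ is definable over $Q$, so it meets $Q$ by the first case. Translating the double coset by such an $n$, we may assume that $C(a)=C(r)$. If instead $a$ is mixed, then $C_N(a)$ is countable, and we use the trivial group on that side. After treating both sides, $X\cap N$ is a countable union of cells, and Proposition \ref{Key} applies.

\emph{Type (E4).} If $C(a)=nC(r)n^{-1}$ with $n\in Q$, then $nC_0(r)n^{-1}\subseteq Q$ meets every coset of $C(a)^m$. If $a$ is mixed, let $a_0$ generate $C_N(a)$. It is a root of $a^{\pm1}$ of standard order, so it is algebraic and lies in $Q$. Since $N$ is algebraically closed, $a_0$ is not a $p$-th power in $\M$ for any prime $p$. So it generates $C(a)/C(a)^m$.
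\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Main}]
Take $\kappa>|\cM|$ in Section \ref{Pair}, so that we may assume $\cM\prec M_0$ as groups. Once the formulas and the index are fixed, the conclusion of the theorem is a first order condition on the parameters. So it suffices to prove it over $M_0$.

By Fact \ref{Elim} and Proposition \ref{Reps}, $c\in\dcl^{eq}(Q(c))$. Hence there are a definable subgroup $H_1$ of finite index and a definable homomorphism $\rho:H_1\to\M^n$ with $c\in\dcl^{eq}(M_0,\rho(c))$. If $\beta\in H^0(M_0)$ lies in the kernel of $\rho$, then $c\beta\equiv_{M_0}c$ and $\rho(c\beta)=\rho(c)$, so $\beta=1$. By saturation and compactness, $\rho$ is injective on some definable subgroup of finite index.

It remains to treat a definable subgroup $H\leq\M^n$, with $n$ minimal. By minimality, $H$ meets each coordinate factor in a nontrivial group $H_i$. This group is normal in the $i$-th projection of $H$.

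Every proper definable subgroup of $\G$ is cyclic \cite{KM,PPST}, so every proper definable subgroup of $\M$ is abelian. By malnormality, $\M$ has no nontrivial abelian normal subgroup. So if the $i$-th projection is $\M$, then $H_i=\M$. Otherwise the projection lies in a centralizer $C(a_i)$. In $\G$, a nontrivial subgroup of a centralizer has finite index in it, and by Theorem \ref{NFCP} this index is bounded in definable families. So $H_i$ contains $C(a_i)^m$ for some $m\geq1$.

The product of these copies of $\M$ and these groups $C(a_i)^m$ has finite index in $H$. Finally, $x\mapsto x^m$ is a definable isomorphism from $C(a_i)$ to $C(a_i)^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Skew}]
In a product as in Theorem \ref{Main}, every abelian normal subgroup is central. Suppose $K$ is an infinite interpretable field or skew field. A finite index subgroup of the affine group $K\rtimes K^*$ contains a nonzero translation and a dilation other than the identity. Its translations therefore form an abelian normal subgroup which is not central. This contradicts Theorem \ref{Main}.

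An infinite definably simple group has no proper definable subgroup of finite index. So it is itself a product as in Theorem \ref{Main}, with a single factor. That factor is not a centralizer, since $C(a)^2$ has index $2$ in $C(a)$.
\end{proof}

\end{document}
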